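\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Uniqueness of Non-compact Inverse Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a complete convex hypersurface in Euclidean space has at most one properly embedded evolution by inverse mean curvature. No convexity, curvature bound or behavior at infinity is required of the solution. Weak solutions in the sense of Huisken and Ilmanen are also unique until they jump to infinity, and for them it suffices that the initial set be asymptotic to a convex cone. We show that the blow-down of an arbitrary solution is the flow of this cone, and that a weak solution is determined by its blow-down. An example shows that uniqueness can fail when the cone is not convex.
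\end{abstract}
\maketitle

\section{Introduction}

A family of hypersurfaces $\Sigma_t=\partial E_t$ in $\R^{n+1}$, $n\ge2$, moves by the {\em inverse mean curvature flow} (IMCF) if its mean curvature $H$ is positive and its outward normal velocity is $1/H$. The time $u(x)$ at which $\Sigma_t$ passes through $x$ then solves
\begin{equation}\label{imcf}
\Div\frac{Du}{|Du|}=|Du|.
\end{equation}

For compact initial data the problem is well posed. Gerhardt \cite{Ge} and Urbas \cite{Ur} solved it for star-shaped hypersurfaces, and Huisken and Ilmanen \cite{HI1} constructed weak solutions, which are unique among those with bounded sublevel sets. In the non-compact case, Daskalopoulos and Huisken \cite{DH} proved existence and uniqueness for two classes of entire graphs, both under global bounds on the initial mean curvature: strictly star-shaped graphs of superlinear growth, and convex graphs between two round cones of equal aperture. Choi and Daskalopoulos \cite{CD} constructed a solution for general convex $C^{1,1}$ data and computed its lifespan, and Choi and Hung \cite{CH} treated singular convex data. Their solution is a limit of compact flows from inside, so it is the innermost one. Xu \cite{Xu} asked to what extent the initial value problem has a unique solution, and showed that an innermost weak solution exists on any manifold. To our knowledge it has remained open, even for convex data, whether there are other solutions.

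\medskip
Can a convex hypersurface flow in more than one way? In the weak setting there is a trivial way. The expanding cylinder has arrival time $u=(n-1)\ln|x'|$, where $x=(x',x_{n+1})$, and each truncation $\min\{u,\tau\}$ is again a weak solution, which jumps to infinity at time $\tau$. The equation
\[
\partial_tH=-\Delta H^{-1}-|A|^2H^{-1}
\]
gives reason to expect less trivial ways. Its diffusion coefficient $H^{-2}$ is typically unbounded at infinity. Singular diffusions of this kind may lose mass through infinity at a freely chosen rate, and then have infinitely many smooth solutions with the same initial data; see \cite{DP} for logarithmic diffusion in the plane.

We show that nothing of this sort happens. By Theorem \ref{thm-convex}, every properly embedded classical solution with convex initial data is the innermost one, and every weak solution is a truncation of it. Theorem \ref{thm-unique} extends the statement on weak solutions to initial sets which are only asymptotic to a convex cone. These may have any topology and need not be mean convex. In particular, uniqueness holds among entire graphs whenever the initial graph has superlinear growth or a convex blow-down (Corollary \ref{cor-graph}). Example \ref{example} shows that convexity of the cone cannot be dropped. We do not treat solutions which are merely immersed.

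The guiding idea is due to Choi and Hung \cite{CH}. A dilation of space takes a solution to a solution without changing time, so tangent cones should evolve by IMCF on the same clock. They proved this for the innermost convex solution, both at singular points and at infinity. We prove it at infinity for every solution (Theorem \ref{thm-blowdown}). The difficulty is that the blow-down of an unknown solution could jump, even if the solution is smooth. We control this by a Harnack inequality in half-spaces (Lemma \ref{lem-harnack}), which forces a blow-down that jumps out of a convex set to fill all of space. This inequality also comes from the scaling property, since the dilations and translations of a half-space preserve both \eqref{imcf} and the hyperbolic metric.

The proof of Lemma \ref{lem-harnack} uses doubling of variables in the manner of Ishii--Lions \cite{IL} and Andrews--Clutterbuck \cite{AC}. Its first part is a form of the interior gradient estimate of \cite{HI1}; see \cite{CL} for recent work on the local regularity of weak solutions. A different Liouville theorem in half-spaces, under an obstacle boundary condition, appears in \cite{Xu}. To return from the blow-down to the solution, we localize the comparison argument of \cite[Theorem 2.2]{HI1} and apply De Giorgi's iteration.

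\section{Preliminaries and Definitions}

We write $\jb{x}=(1+|x|^2)^{1/2}$ and $\ln^+=\max\{\ln,0\}$. If $\phi$ is smooth and $D\phi\neq0$, then $H_\phi=\Div(D\phi/|D\phi|)$ is the mean curvature of its level sets. A non-compact classical solution is not known in advance to extend to a weak solution, so we need a class which contains both.

\begin{definition}
Let $\Omega\subset\R^{n+1}$ be open. A continuous function $u$ on $\Omega$ is a {\em viscosity solution} if, whenever $\phi$ is smooth and $D\phi(x)\ne0$, we have $H_\phi\ge|D\phi|$ at $x$ if $u-\phi$ has a local maximum there, and $H_\phi\le|D\phi|$ at $x$ if $u-\phi$ has a local minimum there.

A locally Lipschitz function $u$ is a {\em weak solution} \cite{HI1} if
\begin{equation}\label{weak}
\int\big(|D(u+g)|-|Du|+g|Du|\big)\ge0
\end{equation}
for every Lipschitz $g$ with compact support in $\Omega$. It is a weak {\em supersolution} if this holds for $g\ge0$, and a weak {\em subsolution} if it holds for $g\le0$.
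\end{definition}

\begin{definition}
Let $E\subset\R^{n+1}$ be closed and non-empty. A {\em viscosity (weak) flow from $E$} is a continuous function $u:\R^{n+1}\to[0,\infty)$ which vanishes on $E$ and is a viscosity (weak) solution off $E$. Its {\em lifespan} is $\sup u$.

A {\em classical solution from $E$} on $(0,\tau)$ is a family of closed sets $E_t\ne\R^{n+1}$ with $\bigcap_tE_t=E$ whose boundaries are smooth and move by IMCF. We require it to be properly embedded, in the sense that $\{(x,t):x\in E_t\}$ is a relatively closed domain with smooth boundary in $\R^{n+1}\times(0,\tau)$.
\end{definition}

\begin{remark}\label{rem-basic}
We will use the following facts.
\begin{enumerate}
\item If $u$ is a viscosity or weak solution, so is $u(R\,\cdot+p)+c$ for $R>0$. Locally uniform limits of viscosity solutions are viscosity solutions. If $u$ is a weak solution, so is $\min\{u,t\}$ \cite[Section 1]{HI1}.

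\item Weak solutions are viscosity solutions. Indeed, suppose $u-\phi$ has a local maximum, which we may take to be strict, at a point where $H_\phi<|D\phi|$. By the divergence theorem $\phi$ is a weak supersolution nearby. This contradicts the local comparison principle (\cite[Theorem 2.2]{HI1}, or Lemma \ref{lem-energy} below with $\zeta=1$). Minima are treated in the same way.

\item Let $u(x)=\inf\{t:x\in E_t\}$ be the arrival time of a classical solution and let $0<t<\tau$. Then $\min\{u,t\}$ is a viscosity flow with lifespan $t$. The only case to check is that of a function $\phi$ touching from above at a point of $\partial E_t$. There $D\phi=\theta Du$ with $0<\theta\le1$, and $\{\phi<t\}\subset E_t$ locally. Hence $H_\phi\ge H_u=|Du|\ge|D\phi|$.

\item Let $u\le t$ be locally Lipschitz. Suppose a vector field $\nu$ satisfies $|\nu|\le1$, $\nu\cdot Du=|Du|$, and $\Div\nu\ge|Du|$ as distributions, with equality on $\{u<t\}$. Then $u$ is a weak solution. To see this, note that replacing $u+g$ by $\min\{u+g,t\}$ does not increase the integral in \eqref{weak}. So we may assume $g\le0$ on $\{u=t\}$, and then the integral is at least $\int g\,(|Du|-\Div\nu)\ge0$.
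\end{enumerate}
\end{remark}

A {\em convex body} is a closed convex set $K\ne\R^{n+1}$ with non-empty interior; it may be unbounded. Its cone at infinity is $C=\bigcap_{R>0}R^{-1}(K-p)$, where $p\in K$. For a closed convex cone $C\neq\R^{n+1}$ we put
\[
T(C)=\ln^+\frac{|\mathbb S^{n-1}|}{P(C)}\in[0,\infty],\qquad
P(C)=\begin{cases}\mathcal H^{n-1}(\partial C\cap\mathbb S^n)&\text{if }\dim C=n+1,\\ 2\mathcal H^{n-1}(C\cap\mathbb S^n)&\text{otherwise.}\end{cases}
\]
Thus $T(C)=\infty$ exactly when $\dim C\le n-1$.

\begin{definition}
If $L$ is a compact, smooth, strictly convex body, let $v_L$ be the arrival time of its classical flow \cite{Ge,Ur}, with $v_L=0$ on $L$. For any convex body $K$ we set
\[
v_K=\inf\{v_L:L\subset\Int K\},\qquad K_t=\overline{\{v_K<t\}}.
\]
\end{definition}

This is the solution considered in \cite{CD} and \cite{CH}. The sets $K_t$ are convex, $v_K$ decreases as $K$ increases, and $v_{RK+p}(Rx+p)=v_K(x)$.

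\begin{theorem}[Choi--Daskalopoulos \cite{CD}; see also {\cite[Remark 3.7]{CH}}]\label{thm-CD}
Let $K$ be a convex body with cone at infinity $C$. Then $\sup v_K=T(C)$. If $\partial K$ is locally $C^{1,1}$, then $K_t$ is a classical solution from $K$ on $(0,T(C))$, and for each compact interval $I\subset(0,T(C))$ there is $\Lambda\ge1$ with
\begin{equation}\label{speed}
1/H\le\Lambda\jb{x}\quad\text{on }\partial K_t,\quad t\in I.
\end{equation}
\end{theorem}

Let us explain how to read this form of the statement from the references. For compact $K$ see \cite{HI2}. If $K$ is unbounded and contains no line, then by \cite[Theorem 1.2]{CD} neither does $K_{\max I}$. So this set lies in a round cone $\{(x-q)\cdot e\ge|x-q|\sin\theta\}$ with $\theta\in(0,\pi/2)$. By \cite[Theorem 1.4]{CD}, compact convex solutions in this cone satisfy $1/H\le c(\theta)(1+t^{-1/2})|x-q|$, and \eqref{speed} follows in the limit. Finally, if $T(C)>0$ and $K=\R^k\times K'$, where $K'$ contains no line, then $K_t=\R^k\times K'_t$. This splitting is noted in the proof of \cite[Claim 3.8]{CH}, and we check it after the next lemma.

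The lemma says that $K_t$ is the innermost solution.

\begin{lemma}\label{lem-inner}
If $u$ is a viscosity flow and $u\le c$ on a convex body $K$, then $u\le c+v_K$. In particular, for all $x,y\in\R^{n+1}$ and $r>0$,
\begin{equation}\label{balls}
\max_{\bar B_r(x)}u\ge u(y)-n\ln^+\frac{|x-y|}{r}.
\end{equation}
\end{lemma}

\begin{proof}
Let $L\subset\Int K$ be compact, smooth and strictly convex, and put $\phi=c+v_L/(1-\e v_L)$ on the bounded set $\{v_L<1/\e\}$. If $u-\phi$ were somewhere positive, it would have a positive maximum. This maximum lies outside $L$, and outside the initial set because $u>0$ there. At that point $H_\phi=|Dv_L|<|D\phi|$, a contradiction. Let $\e\to0$ and take the infimum over $L$. Choosing $K=\bar B_r(x)$ gives \eqref{balls}.
\end{proof}

The proof uses only upper semicontinuity and the test at maxima in $\{u>0\}$, both of which survive decreasing limits. If $K=\R^k\times K'$, it therefore applies to $v_K$, viewed as a function on $\R^{n+1-k}$, and gives $v_K\le v_{K'}$. The opposite inequality is the avoidance principle between the compact flows $L_t$ and the flows $\R^k\times L'_t$.

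\begin{definition}\label{def-asym}
A closed set $E$ is {\em asymptotic to the closed convex cone} $C\ne\R^{n+1}$ if $\dist(x,C)=o(|x|)$ as $x\to\infty$ in $E$, and one of the following holds:
\begin{enumerate}
\item[(a)] $\dim C\le n-1$;
\item[(b)] $\dim C=n$, and $C+B\subset E$ for some ball $B$;
\item[(c)] $\dim C=n+1$, and each compact subset of $\Int C$ lies in $R^{-1}E$ for all large $R$.
\end{enumerate}
\end{definition}

Every convex body is asymptotic to its cone at infinity in this sense.

\section{Evolution at Infinity}

If $\Omega$ is an open half-space, let $\eta=\dist(\cdot,\partial\Omega)$. If $\Omega=B_r(x_0)$, let $\eta=(r^2-|x-x_0|^2)/2r$. In both cases $\eta^{-2}|dx|^2$ is the hyperbolic metric of $\Omega$, and we denote its distance by $\rho$.

\begin{lemma}\label{lem-harnack}
Let $u$ be a viscosity solution in a ball or half-space $\Omega$.
\begin{enumerate}
\item We have $|u(x)-u(y)|\le2n\rho(x,y)$ for $x,y\in\Omega$.
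\item If $\Omega$ is a half-space and $u\ge0$, then for all $x,y\in\Omega$ and $\e>0$,
\[
u(y)\le e^{4n/\e}u(x)+\e\rho(x,y)^2.
\]
In particular, if $u$ vanishes at one point, then it vanishes identically.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts rest on one computation. Let $\lambda\ge1$, let $\Phi=f(\rho(x,y))$ with $f$ smooth, and suppose $u(y)-\lambda u(x)-\Phi(x,y)$ has a local maximum at a pair with $\ell=\rho(x,y)>0$ and $m=f'(\ell)>0$. Let $\gamma:[0,\ell]\to\Omega$ be the hyperbolic geodesic from $x$ to $y$, and put $\omega=(\ln\eta\circ\gamma)'$. We claim that every solution of $J''=J$ satisfies
\begin{equation}\label{twopoint}
\frac mn\Big(J(\ell)^2-\frac{J(0)^2}{\lambda}\Big)\le\Big[JJ'+\omega J^2\Big]_0^\ell .
\end{equation}

The vectors $p=-D_x\Phi$ and $q=D_y\Phi$ point along $\gamma'$ and have lengths $m/\eta(x)$ and $m/\eta(y)$. By the theorem on sums \cite[Theorem 3.2]{CIL}, for each $\delta>0$ there are a limiting subjet $(p,X)$ of $\lambda u$ at $x$ and a limiting superjet $(q,Y)$ of $u$ at $y$ such that
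\begin{equation}\label{sums}
Y(b,b)-X(a,a)\le D^2\Phi\big((a,b),(a,b)\big)+\delta(|a|^2+|b|^2)
\end{equation}
for all vectors $a,b$. Since $p,q\ne0$, the equation gives $\tr_{q^\perp}Y\ge|q|^2$ and $\tr_{p^\perp}X\le|p|^2/\lambda$.

Let $e_1,\dots,e_n$ be parallel normal fields along $\gamma$, orthonormal in the hyperbolic metric, and take $(a,b)=(J(0)e_i(0),J(\ell)e_i(\ell))$. As $Je_i$ is a Jacobi field, the second variation formula shows that the hyperbolic Hessian of $\Phi$ on $(a,b)$ equals $m[JJ']_0^\ell$. On a hyperbolic unit vector $e\perp D\phi$, the hyperbolic Hessian of a function $\phi$ is $D^2\phi(e,e)-\eta\,D\eta\cdot D\phi$. Applying this in each variable, we find
\[
D^2\Phi\big((a,b),(a,b)\big)=m\big[JJ'+\omega J^2\big]_0^\ell.
\]
The Euclidean length of $e_i$ is $\eta$. Summing \eqref{sums} over $i$ and letting $\delta\to0$ therefore proves \eqref{twopoint}.

The function $-\ln\eta$ is a Busemann function for a half-space, and equals $2\ln\cosh(\rho(x_0,\cdot)/2)$ plus a constant for a ball. In both cases $\omega$ is non-increasing and $|\omega|\le1$.

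\medskip
To prove (1), we may assume by exhaustion that $\Omega$ is a ball and that $u$ is continuous on its closure. Suppose $u(y)-u(x)-m\rho(x,y)$ has a positive supremum for some $m>2n$. Along a maximizing sequence $\rho(x,y)$ is bounded above and $|x-y|$ is bounded away from zero. So both points stay in a compact subset of $\Omega$, and the supremum is attained with $x\neq y$. Now \eqref{twopoint}, with $\lambda=1$ and $J(s)=e^s$, gives
\[
\frac mn(e^{2\ell}-1)\le e^{2\ell}(1+\omega(\ell))-(1+\omega(0))\le2(e^{2\ell}-1),
\]
contrary to $m>2n$.

\medskip
To prove (2), let $\lambda=e^{4n/\e}$. By (1),
\begin{equation}\label{upper}
u(y)-\lambda u(x)-\e\rho^2\le2n\rho-\e\rho^2-(\lambda-1)u(x).
\end{equation}
Hence the supremum $S$ of the left side is finite. Suppose $S>0$. Along a maximizing sequence, $u(x_j)$ and $\rho(x_j,y_j)$ are bounded. Compose $u$ with a dilation and a translation of $\Omega$ which together carry a fixed point to $x_j$. These maps preserve $\rho$ and the equation. By (1), a subsequence of the resulting functions converges to a non-negative viscosity solution for which the supremum is again $S$ and is attained, say at $(x,y)$. By \eqref{upper}, $0<\ell<2n/\e$.

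Along a geodesic of the half-space, $J=1/\eta$ is a multiple of $\cosh(s-s_0)$ or of $e^{\pm s}$. Thus $J''=J$ and $JJ'+\omega J^2=0$. So \eqref{twopoint} yields
\[
\lambda\le\frac{\eta(y)^2}{\eta(x)^2}\le e^{2\ell}<e^{4n/\e},
\]
a contradiction.
\end{proof}

By part (1), a viscosity solution on any open set $\Omega$ satisfies $|Du|\le4n/\dist(\cdot,\partial\Omega)$. In particular, $v_K$ is locally Lipschitz off $K$.

The next lemma has no boundary condition, so that it also applies to blow-downs. Its hypothesis \eqref{nondeg} is modeled on \eqref{balls}.

\begin{lemma}\label{lem-main}
Let $K$ be a convex body and let $w\ge0$ be a viscosity solution on $\R^{n+1}\setminus K$. Suppose there are $y\in\R^{n+1}$ and $\tau>0$ such that
\begin{equation}\label{nondeg}
\max_{\bar B_r(x)}w\ge\tau-n\ln^+\frac{|x-y|}{r}
\end{equation}
for every closed ball in the domain of $w$. Then $w\ge\min\{v_K,\tau\}$.
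\end{lemma}

\begin{proof}
An open half-space contains closed balls with $|x-y|/r$ arbitrarily close to $1$. So a function satisfying \eqref{nondeg} has supremum at least $\tau$ on every half-space in its domain.

We may assume $0\in\Int K$ and $T:=\sup v_K>0$. Fix $\e\in(0,T)$. The body $K^\e=K+\bar B_\e$ has $C^{1,1}$ boundary and the same cone at infinity as $K$. Hence $A_t:=(K^\e)_{t+\e}$ is a smooth convex solution for $-\e<t<T-\e$. We will show that
\begin{equation}\label{goal}
w\ge t\quad\text{on }\R^{n+1}\setminus A_t
\end{equation}
for $0\le t<\tau':=\min\{\tau,T-\e\}$. This holds for $t=0$, and it holds at $t_0>0$ if it holds at all earlier times. It therefore suffices to assume \eqref{goal} at some $t_0<\tau'$ and to prove it for a short time afterwards. Write $d(x,t)=\dist(x,A_t)$.

\medskip
{\em Step 1. For every $\sigma>0$,}
\begin{equation}\label{confine}
\inf\{w(x):d(x,t_0)\ge\sigma\jb{x}\}>t_0.
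\end{equation}
Otherwise this set contains points $x_j$ with $w(x_j)\to t_0$. Put $R_j=\jb{x_j}$ and pass to a subsequence along which $R_j\to R\in[1,\infty]$ and $x_j/R_j\to\bar x$. The sets $R_j^{-1}A_{t_0}$ converge locally to a closed convex set $A$, which is a dilate of $A_{t_0}$ or its cone at infinity. Since $\dist(\bar x,A)\ge\sigma$, there is an open half-space $\Omega\ni\bar x$ disjoint from $A$.

By Lemma \ref{lem-harnack}(1), a subsequence of $w(R_j\,\cdot)$ converges locally uniformly on $\Omega$ to a viscosity solution $\bar w\ge t_0$ with $\bar w(\bar x)=t_0$. By Lemma \ref{lem-harnack}(2), $\bar w\equiv t_0$. But $\bar w$ satisfies \eqref{nondeg} with $\lim y/R_j$ in place of $y$. Thus $\tau\le t_0$, a contradiction.

\medskip
{\em Step 2. Comparison for a short time.} Fix $t_1\in(t_0,\tau')$, and let $\Lambda$ be the constant in \eqref{speed} for $\partial A_t$, $t\in[t_0,t_1]$. Let $\sigma_0<1/2$ be a small positive constant, to be chosen depending only on $n$ and $\Lambda$. By \eqref{confine}, for all small $\delta\in(0,t_1-t_0)$ we have $d(x,t_0)<\sigma_0\jb{x}$ on the set $\{x\notin A_{t_0}:w(x)\le t_0+\delta\}$. On this set consider
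\[
G(x)=\big(t_0+\delta-w(x)\big)\,\frac{d(x,w(x))}{\jb{x}^2}.
\]
If $G\equiv0$, then \eqref{goal} holds on $[t_0,t_0+\delta]$. Suppose not. Since $G$ tends to zero at $\partial A_{t_0}$ and at infinity, it has a positive maximum at some $\bar x$. Put
\[
\bar t=w(\bar x)\in[t_0,t_0+\delta),\qquad\bar d=d(\bar x,\bar t)>0,\qquad\sigma=\bar d/\jb{\bar x}<\sigma_0 .
\]
Let $\kappa_i\ge0$ be the principal curvatures and $\psi=1/H$ the speed at the point of $A_{\bar t}$ nearest to $\bar x$. As $0\in A_{\bar t}$, that point has norm at most $|\bar x|$, so $\psi\le\Lambda\jb{\bar x}$. By convexity $d$ is smooth near $(\bar x,\bar t)$, and at this point
\[
\partial_td=-\psi,\qquad D^2d\ge0,\qquad D^2d\,(Dd,\cdot)=0,\qquad
\Delta d=\sum_i\frac{\kappa_i}{1+\bar d\kappa_i}\ge\frac1{\psi+\bar d}.
\]

Define
\[
\varphi(x,t)=d(x,t)-\frac{G(\bar x)}{t_0+\delta-t}\jb{x}^2 .
\]
Then $\varphi(x,w(x))\le0$ near $\bar x$, with equality at $\bar x$. At $(\bar x,\bar t)$ we have
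\[
-\partial_t\varphi\ge\psi+\frac{\bar d}\delta,\qquad|D\varphi-Dd|\le2\sigma,\qquad D^2\varphi=D^2d-\frac{2\sigma}{\jb{\bar x}}I.
\]
The component of $\nu=D\varphi/|D\varphi|$ orthogonal to $Dd$ has length at most $2\sigma$. Using $\psi+\bar d\le2\Lambda\jb{\bar x}$, we get
\[
\tr_{\nu^\perp}D^2\varphi\ge(1-4\sigma^2)\Delta d-\frac{2n\sigma}{\jb{\bar x}}\ge\frac{1-4\sigma^2-4n\Lambda\sigma}{\psi+\bar d}.
\]

The equation $\varphi(x,\phi(x))=0$ defines a smooth function $\phi$ near $\bar x$ which touches $w$ from below there, and $D\phi=D\varphi/|\partial_t\varphi|\neq0$. The inequality $H_\phi\le|D\phi|$ reads
\[
|\partial_t\varphi|\,\tr_{\nu^\perp}D^2\varphi\le|D\varphi|^2\le(1+2\sigma)^2.
\]
If $\sigma_0$ is small, it follows that $\psi+\bar d/\delta\le(1+c\sigma)(\psi+\bar d)$ with $c=c(n,\Lambda)$. Since $\sigma\psi\le\Lambda\bar d$, we obtain $1/\delta\le1+c+c\Lambda$. This is false for small $\delta$, and \eqref{goal} is proved.

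\medskip
As $v_{K^\e}\le T$, \eqref{goal} gives $w\ge\min\{v_{K^\e}-\e,\tau\}$. If $\bar B_r\subset K$, then $K^\e\subset(1+\e/r)K$, so $v_{K^\e}(x)\ge v_K(x/(1+\e/r))$. We let $\e\to0$ and use the continuity of $v_K$ off $K$.
\end{proof}

\begin{theorem}\label{thm-convex}
Let $K$ be a convex body with cone at infinity $C$.
\begin{enumerate}
\item If $u$ is a viscosity or weak flow from any closed subset of $K$, then $u\ge\min\{v_K,\sup u\}$ off $K$.
\item If $u$ is a viscosity or weak flow from $K$, then $u=\min\{v_K,\sup u\}$ off $K$.
\item If $E_t$ is a classical solution from $K$ on $(0,\tau)$, then $\tau\le T(C)$ and $E_t=K_t$ for all $t\in(0,\tau)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{balls}, Lemma \ref{lem-main} applies to $u$ with $\tau=u(y)$ whenever $u(y)>0$. This proves (1). Part (2) follows from (1) and Lemma \ref{lem-inner}. For (3), let $u$ be the arrival time of $E_t$ and let $t<\tau$. By Remark \ref{rem-basic}(3) and part (2), $\min\{u,t\}=\min\{v_K,t\}$ off $K$. Hence $t\le\sup v_K=T(C)$ and $E_t=\overline{\{u<t\}}=K_t$.
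\end{proof}

We turn to initial sets which are not convex. For a closed convex cone $C\neq\R^{n+1}$, of any dimension, define the arrival time of its flow as the increasing limit
\[
V_C=\lim_{\e\downarrow0}v_{C+\bar B_\e}\quad\text{on }\R^{n+1}\setminus C .
\]
This function is homogeneous of degree zero, and $\sup V_C=T(C)$ by Theorem \ref{thm-CD}. If $C$ lies in an $(n-1)$-dimensional subspace $\Pi$, comparison with cylinders gives $v_{C+\bar B_\e}\ge\ln^+(\dist(\cdot,\Pi)/\e)$. Together with the gradient estimate, this shows that $V_C\equiv\infty$ when $\dim C\le n-1$.

\begin{theorem}\label{thm-blowdown}
Let $E$ be asymptotic to a convex cone $C$, and let $u$ be a viscosity flow from $E$ with lifespan $\tau$. Then $\tau\le T(C)$, and
\[
\lim_{R\to\infty}u(Rx)=\min\{V_C(x),\tau\}\quad\text{for every }x\notin C.
\]
\end{theorem}

\begin{proof}
Let $R_j\to\infty$. Each compact set disjoint from $C$ is disjoint from $R_j^{-1}E$ for large $j$. By the gradient estimate, a subsequence of $u(R_j\,\cdot)$ converges locally uniformly off $C$ to a function $w\le\tau$, which on each component is a viscosity solution or identically $\infty$.

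We first show $w\le V_C$. In case (a) of Definition \ref{def-asym} there is nothing to prove. In case (b), if $C+\bar B_r(p)\subset E$, then Lemma \ref{lem-inner} gives
\[
u(R_jx+p)\le v_{C+\bar B_{r/R_j}}(x)\le V_C(x).
\]
In case (c), every compact, smooth, strictly convex $L\subset\Int C$ lies in $R_j^{-1}E$ for large $j$. Lemma \ref{lem-inner} then gives $w\le v_L$, so $w\le v_C$. Choose $p$ with $\bar B_1(p)\subset C$. Then $C+\bar B_\e\subset C-\e p$, so $w(x+\e p)\le v_C(x+\e p)\le V_C(x)$ for small $\e$, and we let $\e\to0$.

If $\dim C\ge n$, it follows that $w\le T(C)<\infty$. If $\dim C\le n-1$, the complement of $C$ is connected, so $w$ is finite or $w\equiv\infty$. In the latter case $\tau=T(C)=\infty$ and $w=\min\{V_C,\tau\}$.

Suppose $w$ is finite. Rescaling \eqref{balls}, we see that $w$ satisfies \eqref{nondeg} with $y=0$ and with any value of $u$ in place of $\tau$. Hence $\tau\le\sup w\le T(C)$. Applying Lemma \ref{lem-main} to the bodies $C+\bar B_\e$ and letting $\e\to0$, we obtain $w\ge\min\{V_C,\tau\}$. So every subsequential limit equals $\min\{V_C,\tau\}$.
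\end{proof}

It remains to recover a weak flow from its blow-down. The barrier of Lemma \ref{lem-main} is not available, because a weak flow may jump and has no positive lower bound on $H$. We use the following scale invariant estimate instead.

\begin{lemma}\label{lem-energy}
Let $u\ge0$ be a weak supersolution and $v\le M$ a weak subsolution on an open set $\Omega$. For $\e>0$ and $s\ge0$ put $w=v-(1+\e)u$ and $w_s=(w-s)_+$. If $\zeta$ is Lipschitz, $0\le\zeta\le1$, and $\zeta w_s$ has compact support in $\Omega$, then
\[
\|\zeta w_s^2\|_{L^{(n+1)/n}}\le c(n,\e,M)\int w_s|D\zeta|.
\]
\end{lemma}

\begin{proof}
We may assume $s<M$. Write $\tilde u=(1+\e)u$ and $\kappa=1/(1+\e)$. For $r\in[s,M]$ let
\[
\alpha(r)=\int\zeta w_r|D\tilde u|,\qquad\beta(r)=\int\zeta w_r|Dv|,\qquad e(r)=\int w_r|D\zeta|,\qquad z=\alpha-\beta.
\]
The function $z$ is Lipschitz, $z(M)=0$, and $z'(r)=\int_{\{w>r\}}\zeta(|Dv|-|D\tilde u|)$ for almost every $r$. On $\{w>r\}$ we have
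\begin{align*}
|D(v-\zeta w_r)|&\le(1-\zeta)|Dv|+\zeta|D\tilde u|+w_r|D\zeta|,\\
|D(\tilde u+\zeta w_r)|&\le(1-\zeta)|D\tilde u|+\zeta|Dv|+w_r|D\zeta|.
\end{align*}
Use \eqref{weak} for $v$ with $g=-\zeta w_r$, and for $u$ with $g=\kappa\zeta w_r$. This gives
\[
z'+\beta\le e,\qquad-z'\le\kappa\alpha+e.
\]
Adding these, we get $\beta\le\kappa\alpha+2e$, that is, $(1-\kappa)\alpha\le z+2e$. The second inequality then becomes $-z'\le\e^{-1}(z+2e)+e$. Since $e$ is non-increasing and $z(M)=0$, Gronwall's inequality yields $z(s)\le c\,e(s)$. Hence $\alpha(s)+\beta(s)\le c\,e(s)$, with a larger $c=c(\e,M)$. Finally,
\[
\int|D(\zeta w_s^2)|\le2\alpha(s)+2\beta(s)+Me(s),
\]
and the Sobolev inequality completes the proof.
\end{proof}

\begin{theorem}\label{thm-unique}
Let $u$ and $v$ be weak flows from the same closed set $E$.
\begin{enumerate}
\item If $u$ and $v$ are bounded, and $(u-v)(R_j\,\cdot)\to0$ in measure on $B_2$ for some sequence $R_j\to\infty$, then $u=v$.
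\item If $E$ is asymptotic to a convex cone and $\sup u\le\sup v$, then $u=\min\{v,\sup u\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), fix $\e>0$ and let $w=(v-(1+\e)u)(R_j\,\cdot)$. For $k\ge0$ put
\[
s_k=(2-2^{-k})\e,\qquad r_k=1+2^{-k},\qquad a_k=|\{w>s_k\}\cap B_{r_k}|.
\]
The closed set $\{w\ge\e\}$ is disjoint from $R_j^{-1}E$. So Lemma \ref{lem-energy} applies with $s=s_k$ and a cutoff $\zeta$ which is supported in $\bar B_{r_k}$, equals $1$ on $B_{r_{k+1}}$, and satisfies $|D\zeta|\le2^{k+1}$. It gives
\[
(2^{-k-1}\e)^2\,a_{k+1}^{n/(n+1)}\le c\,2^ka_k .
\]
Thus $a_{k+1}\le c\,64^ka_k^{1+1/n}$, with a new constant $c$ independent of $j$ and $k$. This recursion forces $a_k\to0$ if $a_0$ is below a threshold depending only on $c$ and $n$. By hypothesis, $a_0\to0$ as $j\to\infty$. Hence $v\le(1+\e)u+2\e$ on $B_{R_j}$ for all large $j$. Letting $j\to\infty$ and then $\e\to0$ gives $v\le u$, and (1) follows by symmetry.

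For (2), let $t\le\sup u$ be finite and non-negative. The weak flows $\min\{u,t\}$ and $\min\{v,t\}$ both have lifespan $t$. By Theorem \ref{thm-blowdown}, their blow-downs converge to $\min\{V_C,t\}$ off the cone $C$. They converge to $0$ on $\Int C$, and $\partial C$ is a null set. So (1) gives $\min\{u,t\}=\min\{v,t\}$. Now let $t\to\sup u$.
\end{proof}

\begin{remark}[Existence and lifespan]\label{rem-exist}
Suppose each point of $E$ lies in a closed ball contained in $E$, as is the case for the closure of a $C^{1,1}$ domain. Exhaust $\Int E$ by bounded smooth open sets. By \cite[Theorems 3.1 and 2.2]{HI1}, their closures have weak flows $u^j$ which tend to $\infty$ at infinity and decrease with $j$. The limit $u_E$ is a weak solution off $E$, by the gradient estimate and the compactness theorem \cite[Theorem 2.1]{HI1}. By \eqref{balls}, it is continuous and vanishes on $E$. So $u_E$ is a weak flow from $E$; compare \cite{Xu}.

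Suppose also that $E$ is asymptotic to a convex cone $C$ containing no line. If $C'\neq\R^{n+1}$ is a closed convex cone with non-empty interior and $C\setminus\{0\}\subset\Int C'$, then $E$ lies in a translate of $C'$. Theorem \ref{thm-convex}(1), applied to the $u^j$, gives $\sup u_E\ge T(C')$. As $C'$ decreases to $C$ we have $T(C')\to T(C)$ \cite{CD}, so $\sup u_E=T(C)$ by Theorem \ref{thm-blowdown}. Hence the weak flows from $E$ are exactly the functions
\[
\min\{u_E,\tau\},\qquad0\le\tau\le T(C).
\]
\end{remark}

\begin{corollary}\label{cor-graph}
Let $f_0:\R^n\to\R$ be continuous. Suppose either that $f_0(x)/|x|\to\infty$ as $|x|\to\infty$, or that $f_0(R\,\cdot)/R$ converges locally uniformly to a convex function as $R\to\infty$. Then any two solutions of IMCF through smooth entire graphs, starting from the epigraph of $f_0$, agree as long as both exist.
\end{corollary}

\begin{proof}
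The epigraph is asymptotic to a ray in the first case, and to the epigraph of the limit in the second. Let $u$ be the arrival time of one of the solutions, and let $t>0$ be a time at which both exist. Put $\nu=Du/|Du|$ on $\{0<u\le t\}$, and extend $\nu$ below $\Sigma_t$ to be independent of $x_{n+1}$. There $\Div\nu$ equals the mean curvature of $\Sigma_t$, which is positive. By Remark \ref{rem-basic}(4), $\min\{u,t\}$ is a weak flow with lifespan $t$. Now apply Theorem \ref{thm-unique}(2).
\end{proof}

We close by showing that Theorem \ref{thm-unique}(2) fails for a non-convex cone at infinity.

\begin{example}[Two faces of a pyramid]\label{example}
In $\R^3$ let
\[
F=\{|x_1|\le\sqrt2\,x_3,\ |x_2|\le x_3\},\qquad S=F\cap\{|x_1|=\sqrt2\,x_3\},\qquad E=S+\bar B_1 .
\]
The two faces which make up $S$ are sectors of angle $\pi/3$. The other two faces of $F$ have angle $\pi/2$. Thus $P(F)=5\pi/3$ and $T(F)=\ln(6/5)$. We exhibit two weak flows from $E$, neither of which is a truncation of the other.

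\medskip
{\em A non-zero flow which vanishes on $F$.} Let $K=F+\bar B_1$ and $0<t<\ln(6/5)$. The function $\min\{v_K,t\}$ is locally Lipschitz, by the local bound on $H$ for $C^{1,1}$ data (see \cite[Proposition 2.11]{DH} and \cite{CD}). On $K$ define
\[
\nu=\tfrac1{\sqrt2}(0,\pm1,-1)\ \text{ where }\pm\sqrt2\,x_2>|x_1|,\qquad
\nu=(\mp1,0,0)\ \text{ where }\pm x_1>\sqrt2\,|x_2|.
\]
The normal components agree across the planes $x_1=\pm\sqrt2\,x_2$, so $\Div\nu=0$. The set $\partial K\setminus E$ consists of translates of the two open faces of angle $\pi/2$, and there $\nu$ is the outward normal of $K$.

Extend $\nu$ by $Dv_K/|Dv_K|$ on $K_t\setminus K$, and by $D\dist(\cdot,K_t)$ outside $K_t$. By convexity, the normals of $K_s$ converge to those of $K$ as $s\to0$, so $\nu$ is continuous across $\partial K\setminus E$. It is also continuous across $\partial K_t$, and $\Div\nu\ge0$ outside $K_t$. By Remark \ref{rem-basic}(4), $\min\{v_K,t\}$ is a weak flow from $E$.

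\medskip
{\em A flow which does not vanish on $F$.} We show that the flow $u_E$ of Remark \ref{rem-exist} has this property. Surround the two arcs of $S\cap\mathbb S^2$ by thin, smooth, strictly convex discs, and move their boundaries by IMCF in $\mathbb S^2$ for a short time $t_1$. We can arrange that the discs remain disjoint, stay in the open upper hemisphere, miss the north pole, and have total perimeter less than $5\pi/3$. Let $G_s$ be the union of the closed cones over them at time $s$. Away from the origin, $\partial G_s$ is a smooth solution. Let $b$ be its arrival time, truncated at $t_1$.

The set $G_{t_1}$ minimizes perimeter among its supersets which agree with it outside a compact set. Indeed, intersecting a competitor with the convex hull of $G_{t_1}$ does not increase its perimeter. Each spherical slice of the result, rescaled to $\mathbb S^2$, lies in a hemisphere and contains both discs. If the discs lie in different components of the slice, its perimeter is at least their total perimeter. If they lie in one component, its perimeter is at least that of their convex hull, which is at least $5\pi/3$. The coarea formula now gives the assertion.

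Consequently, a competitor $A$ for $\{b<s\}$, $s\le t_1$, in the functional $\operatorname{Per}(A)-\int_A|Db|$ may be replaced by $A\cap G_{t_1}$. Inside $G_{t_1}$, the divergence theorem for $Db/|Db|$ shows that $\{b<s\}$ is minimizing. By \cite[Lemma 1.1]{HI1}, this means that $b$ is a weak solution off $G_0$.

Choose $R$ with $E\setminus G_0\subset B_R$, and a cutoff $\zeta$ equal to $0$ on $B_R$ and to $1$ off $B_{2R}$. Apply Lemma \ref{lem-energy} to $u^j$ and $b$, with $s=\e=t_1/2$. The support condition holds because $u^j\to\infty$ at infinity, and the right side is bounded independently of $j$. Hence
\[
\zeta\,\big(b-(1+\e)u_E-\e\big)_+^2\in L^{3/2}(\R^3).
\]
But $b=t_1$ on an open cone about the positive $x_3$-axis which lies in $F$. So $u_E$ cannot vanish identically on $F$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AC} B. Andrews and J. Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE \textbf{6} (2013), 1013--1024.

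\bibitem{CL} W.-C. Chen and C.-K. Lien, \emph{Local regularity and $p$-harmonic approximation for weak inverse mean curvature flow}, arXiv:2611.10533.

\bibitem{CD} B. Choi and P. Daskalopoulos, \emph{Evolution of non-compact hypersurfaces by inverse mean curvature}, Duke Math. J. \textbf{170} (2021), 2755--2803. Numbering as in arXiv:1811.04594.

\bibitem{CH} B. Choi and P.-K. Hung, \emph{Inverse mean curvature flow with singularities}, arXiv:1811.04497 (2018).

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem{DP} P. Daskalopoulos and M. del Pino, \emph{On a singular diffusion equation}, Comm. Anal. Geom. \textbf{3} (1995), 523--542.

\bibitem{DH} P. Daskalopoulos and G. Huisken, \emph{Inverse mean curvature evolution of entire graphs}, Calc. Var. Partial Differential Equations \textbf{61} (2022), Paper No. 53.

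\bibitem{Ge} C. Gerhardt, \emph{Flow of nonconvex hypersurfaces into spheres}, J. Differential Geom. \textbf{32} (1990), 299--314.

\bibitem{HI1} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{HI2} G. Huisken and T. Ilmanen, \emph{Higher regularity of the inverse mean curvature flow}, J. Differential Geom. \textbf{80} (2008), 433--451.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{Ur} J. Urbas, \emph{On the expansion of starshaped hypersurfaces by symmetric functions of their principal curvatures}, Math. Z. \textbf{205} (1990), 355--372.

\bibitem{Xu} K. Xu, \emph{Inverse mean curvature flow with outer obstacle}, arXiv:2405.15181.

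\end{thebibliography}

\end{document}
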